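\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Setting}[Th]{Setting}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Measurable embeddings between mapping class groups\\ of different surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a measurable embedding of $\Mod(\Sigma)$ into $\Mod(\Sigma')$, where $\Sigma$ has complexity at least $2$, is a measure equivalence in two situations: when the complexity of $\Sigma'$ is at most that of $\Sigma$, and when $\Sigma$ is closed and $|\chi(\Sigma')|<\frac32|\chi(\Sigma)|$. The case $\Sigma=\Sigma'$ is a theorem of Gurieva. The second situation appears to be new even for injective homomorphisms defined on finite-index subgroups. We deduce that, in genus at least $3$, the Birman exact sequence has no measurable section, and no finite-index subgroup of the mapping class group is realised by measure-preserving homeomorphisms.
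\end{abstract}

\tableofcontents

\section*{Introduction}

A mapping class group rarely fits inside another one of comparable size. Algebraically, Ivanov and McCarthy \cite{IM} proved that, with a few exceptions, an injection between mapping class groups whose complexities differ by at most one is an isomorphism. Aramayona and Souto \cite{AS} classified the homomorphisms from genus $g\geq 6$ to genus less than $2g-1$; see also \cite{dP}. Such results use torsion, or relations between Dehn twists, that disappear in finite-index subgroups, and for these much less is known. Shackleton \cite{Sh} treated targets whose complexity does not exceed that of the source, Katayama and Kuno \cite{KK} obtained monotonicity conditions, and Chen and Salter \cite{CS} ruled out virtual sections of the Birman exact sequence in genus at least $4$. Geometrically, Bowditch \cite{Bo} described the quasi-isometric embeddings between mapping class groups of equal complexity at least $4$.

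We work in measured group theory. Let $H$ and $G$ be countable groups. A \emph{measurable embedding coupling} from $H$ to $G$ is a nonzero standard measured space $\Omega$ with commuting free measure-preserving actions of $G$ and $H$, both having Borel fundamental domains, that of $G$ being of finite measure. It is a \emph{measure equivalence coupling} if the fundamental domain of $H$ has finite measure too. An injection of a finite-index subgroup of $H$ into $G$ gives a measurable embedding.

Write $\Sigma_{g,p}$ for the orientable surface of genus $g$ with $p$ punctures, $\Sigma_g=\Sigma_{g,0}$, and $\kappa(\Sigma_{g,p})=3g-3+p$ for the complexity. Building on Kida's measure equivalence rigidity theorem and its methods \cite{Ki09,Ki10}, Gurieva \cite{Gu} showed that every measurable embedding of $\Mod(\Sigma)$ into itself is a measure equivalence when $\kappa(\Sigma)\geq2$, and that a measurable embedding cannot decrease the complexity. Our main theorem allows the target to be a different, and larger, surface.

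\begin{Theorem}\label{main}
Let $\Sigma$ and $\Sigma'$ be connected orientable finite-type surfaces without boundary, with $\kappa(\Sigma)\geq2$ and $\kappa(\Sigma')\geq1$. Assume that one of the following holds:
\begin{enumerate}[(a),noitemsep]
\item $\kappa(\Sigma')\leq\kappa(\Sigma)$;
\item $\Sigma$ is closed and $|\chi(\Sigma')|<\frac32|\chi(\Sigma)|$.
\end{enumerate}
Then every measurable embedding coupling from $\Mod(\Sigma)$ to $\Mod(\Sigma')$ is a measure equivalence coupling. One exists if and only if $\Sigma$ and $\Sigma'$ are homeomorphic or form one of the pairs $\{\Sigma_{0,5},\Sigma_{1,2}\}$, $\{\Sigma_{0,6},\Sigma_2\}$.
\end{Theorem}

Condition (a) is optimal for every value of $\kappa(\Sigma)$, since $\Mod(\Sigma_{0,p})$ virtually embeds into $\Mod(\Sigma_{0,p+1})$ with infinite index. The constant $\frac32$ in (b) is the best one valid in all genera, since the Birman exact sequence virtually splits in genus $2$. In genus $g\geq3$, however, we expect the optimal constant to be $2$, the value given by lifting to an unramified double cover. We do not prove this: the range $3g-3\leq|\chi(\Sigma')|<4g-4$ is left open.

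\begin{Corollary}\label{cor:genus}
Let $g,h\geq2$ and $p\geq1$. If $\Mod(\Sigma_g)$ measurably embeds into $\Mod(\Sigma_h)$, then $h=g$ or $h\geq(3g-1)/2$. If it measurably embeds into $\Mod(\Sigma_{g,p})$, then $p\geq g-1$. In particular, these bounds hold for injective homomorphisms defined on finite-index subgroups of $\Mod(\Sigma_g)$.
\end{Corollary}

Our proof applies to every subgroup of $\Mod(\Sigma)$ that contains a nontrivial power of each Dehn twist. We call such a subgroup \emph{twist-rich}. Finite-index subgroups are twist-rich, and so is the group generated by the $N$-th powers of all twists.

\begin{Corollary}\label{cor:birman}
Let $g\geq3$ and let $H\leq\Mod(\Sigma_g)$ be twist-rich. For no probability measure-preserving action $H\curvearrowright X$ is there a measurable cocycle $H\times X\to\Mod(\Sigma_{g,1})$ that projects to $(h,x)\mapsto h$. In particular, the Birman exact sequence does not split over $H$.
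\end{Corollary}

For homomorphisms, $H$ of finite index and $g\geq4$, this is the theorem of Chen and Salter \cite{CS}. They also treat finite-index subgroups of the Torelli group, which we do not. The range $g\geq3$ is optimal.

\begin{Corollary}\label{cor:nielsen}
Let $g\geq3$. No twist-rich subgroup of $\Mod(\Sigma_g)$ lifts to a group of homeomorphisms of $\Sigma_g$ preserving a Borel probability measure.
\end{Corollary}

This should be compared with Markovic's theorem for the whole group \cite{Ma}, which needs no invariant measure, and with the theorem of Chen and Markovic on area-preserving realisations of the Torelli group \cite{CM}.

\medbreak
As in \cite{Ki10,Gu}, we study the images of Dehn twists, and we end by building an equivariant map from the coupling to the set of isomorphisms between the curve graphs. Kida's theory attaches to each curve $a$ of $\Sigma$ a family $\theta(a)$ of disjoint curves and subsurfaces of $\Sigma'$. Similar families were used for right-angled Artin groups by Kim and Koberda \cite{KiKo} and, in the measurable setting, by Abgrall, Gurieva and Horbez \cite{AGH}. We isolate three properties of $\theta$, after which no measure theory is needed. Case (a) then follows from a short count, without the maximal decompositions of \cite{Gu}.

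Case (b) cannot follow from intersection patterns alone, because the curve graph of $\Sigma_g$ embeds isometrically into that of $\Sigma_{g,1}$ \cite{RS}. The extra input is Poincar\'e recurrence. A count of Euler characteristics gives a subsurface of genus $2$ on which $\theta$ is induced by an embedding. Twisting there moves certain geodesics of the target monotonically, and a motion that is both monotone and recurrent is stationary (Lemma~\ref{lem:sandwich}). This lets us extend the embedding to all of $\Sigma$.

\paragraph{Structure of the paper.} Section~\ref{sec:top} contains the topological preliminaries. Section~\ref{sec:meas} recalls Kida's results and constructs $\theta$. Section~\ref{sec:rig} proves the rigidity of $\theta$, and Section~\ref{sec:concl} deduces Theorem~\ref{main} and its corollaries.

\section{Mapping class groups and combinatorics of surfaces}\label{sec:top}

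\subsection{Curves and domains}

We refer to \cite{FM} for background. Curves are essential, simple, closed, and taken up to isotopy. Two curves are \emph{disjoint} if their intersection number is zero. We write $T_a$ for the Dehn twist about $a$ and $\C(\Sigma)$ for the curve graph.

A \emph{subsurface} is a component, of complexity at least $1$, of the complement of a multicurve. We add its boundary when we draw arcs on it, and $\C(S)$ denotes the set of nonperipheral curves of $S$. A \emph{domain} is a curve or a subsurface. Two domains are \emph{compatible} if they are equal or have disjoint representatives, and otherwise they \emph{cross}. A domain \emph{misses} a subsurface if it has a representative disjoint from it; thus the boundary curves of $S$ miss $S$. We use the same words for families of domains. A mapping class is \emph{supported on} a compatible family if it is a product of mapping classes supported in its members, curves being regarded as annuli. It then preserves every domain compatible with the family.

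A \emph{torus} will always be a one-holed torus. An essential arc of a torus is disjoint from a unique curve, its \emph{slope}. Two arcs of distinct slopes are disjoint exactly when their slopes meet once. An injective map between the sets of curves of two tori that preserves intersection number one is induced by a homeomorphism \cite[Lemma~15]{Sh}.

By Ivanov \cite{Iv}, $\Mod(\Sigma')$ has a torsion-free finite-index subgroup $G$ that is \emph{pure}. This means that $G$ fixes the punctures, and that an element of $G$ preserving a finite set of curves fixes each of them, with its sides, and is trivial on the surface that they fill, up to boundary twists.

\begin{Th}[Ivanov, Korkmaz, Luo, see \cite{Lu}; Shackleton {\cite[Theorem~1]{Sh}}]\label{th:shackleton}
Let $\kappa(\Sigma)=\kappa(\Sigma')\geq2$. Every injective simplicial map $\C(\Sigma)\to\C(\Sigma')$ is an isomorphism. One exists if and only if the surfaces are homeomorphic or form one of the two pairs in Theorem~\ref{main}. The map $\Mod(\Sigma)\to\operatorname{Aut}\C(\Sigma)$ has finite kernel and finite-index image.
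\end{Th}

If $a$ and $b$ are disjoint and $c$ meets each of them once, then $T_ac$ and $T_bc$ are disjoint, as one sees in a neighbourhood of $a\cup c\cup b$. Hence
\begin{equation}\label{eq:path}
\text{consecutive terms of the sequence } c_k=(T_aT_b^{-1})^kc,\ k\in\mathbb Z,\ \text{ are disjoint.}
\end{equation}

\subsection{Two lemmas in genus two}

Let $R$ be a compact surface of genus $2$ with one boundary component. By Humphries' theorem, its mapping class group relative to the boundary is generated by the twists about a chain of five curves $a_1,\dots,a_5$.

Fix two points of $\partial R$, and consider the nonseparating arcs joining them, up to isotopy fixing the endpoints. A \emph{move} replaces such an arc $u$ by $T_aT_b^{-1}u$, where $a$ and $b$ meet $u$ once and lie in disjoint tori, each of which meets $u$ in one arc.

\begin{Lemma}\label{lem:moves}
Any two such arcs are related by a sequence of moves.
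\end{Lemma}
\begin{proof}
The equivalence relation $\sim$ generated by moves is invariant under $\Mod(R)$. This group is transitive on our arcs, and the Humphries curves can be chosen to meet a given arc $u$ at most once. So it suffices to show that $T_bu\sim u$ when $b$ meets $u$ once.

Choose disjoint tori $O_1$ and $O_2\supset b$, each meeting $u$ in one arc. In $O_1$, let $d_0$ be the slope of $u$, let $d_1$ meet $d_0$ once, and let $d_2=T_{d_0}^{-1}d_1$, so that $T_{d_1}T_{d_0}=T_{d_0}T_{d_2}$. Single moves give $T_{d_1}u\sim T_bu\sim T_{d_2}u$ and
$$T_{d_1}u=T_{d_0}T_{d_2}u\sim T_bT_{d_2}u=T_{d_2}T_bu.$$
Thus $T_{d_2}u\sim T_{d_2}T_bu$, and $u\sim T_bu$.
\end{proof}

\begin{Lemma}\label{lem:genus2}
Let $\iota$ be a map from the nonseparating curves of $R$ to $\C(\Sigma')$ that preserves intersection numbers $0$ and $1$. Assume that there is a sign $\varepsilon$ such that $\iota(T_a^{\pm1}b)=T_{\iota(a)}^{\pm\varepsilon}\iota(b)$ whenever $a$ and $b$ meet once. Then $\iota$ is induced by an embedding $j:R\to\Sigma'$.
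\end{Lemma}
\begin{proof}
The curves $\iota(a_i)$ form a chain. Let $N$ and $N'$ be regular neighbourhoods of the two chains. Choose a homeomorphism $j:N\to N'$ with $j(a_i)=\iota(a_i)$ and with orientation sign $\varepsilon$. For every word $w$ in the twists $T_{a_i}^{\pm1}$, viewed as a homeomorphism of $N$, we have $\iota(wa_i)=j(wa_i)$. This follows by induction on the length of $w$ from the identity $wT_{a_k}^{\pm1}a_i=T_{wa_k}^{\pm1}(wa_i)$.

The surface $N$ is the double cover of a disc branched at six points, and $a_i$ covers the segment from the $i$-th point to the next. Choose $w$ so that $wa_5$ covers an arc from the fifth point to the sixth which, together with the fifth segment, encloses the four other points. The curves $a_5$ and $wa_5$ meet twice. They cut $N$ into a two-holed torus and two annuli, each annulus being a bigon with a component of $\partial N$ inside it.

One component of $\partial N$ bounds a disc in $R$, so $a_5$ and $wa_5$ are disjoint in $R$. Their images are then disjoint in $\Sigma'$, and by the bigon criterion a component of $\partial N'$ bounds a disc. The deck involution of $N$ preserves every $wa_i$ and exchanges the boundary components. After composing with it if necessary, $j$ extends to $R$. Finally, every nonseparating curve of $R$ has the form $wa_1$.
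\end{proof}

\section{Measurable embeddings and twist systems}\label{sec:meas}

\begin{Setting}\label{setting}
Let $\kappa(\Sigma)\geq2$ and $\kappa(\Sigma')\geq1$. Let $H\leq\Mod(\Sigma)$ be twist-rich, and let $t_a$ be the least positive power of $T_a$ in $H$. Let $G\leq\Mod(\Sigma')$ be pure and of finite index, and let $\Omega$ be a measurable embedding coupling from $H$ to $G$.
\end{Setting}

We ignore null sets. Let $X$ be a fundamental domain for $G$. The condition $h\cdot x=\rho(h,x)hx\in X$ defines a measure-preserving action of $H$ on $X$ and a cocycle $\rho:H\times X\to G$. For $U\subseteq X$, write $\gen h|_U$ for the groupoid of pairs $(h^n,x)$ with $x$ and $h^n\cdot x$ in $U$. We always take $U$ of positive measure and inside a single translate of a fundamental domain for $H$. Then $\rho$ has trivial kernel over $U$.

\subsection{Canonical reduction, after Kida}

The group $H$ acts on $X\times\C(\Sigma')$ by $h(x,\gamma)=(h\cdot x,\rho(h,x)\gamma)$, preserving the product with the counting measure. Let $Y(h)$ be the essential union of the $h$-invariant subsets of finite measure, and let $\Fix_x(h)$ be its fibre over $x$.

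A subset of finite measure has finite fibres. By purity, the set of $x$ for which $\Fix_x(h)$ contains a given finite set $\Gamma$ is therefore a countable union of sets $U$ such that $\rho(\gen h|_U)$ fixes every curve of $\Gamma$. Conversely, if $\rho(\gen h|_U)$ fixes $\gamma$, then $U\times\{\gamma\}\subseteq Y(h)$. So $\Fix_x(h)$ contains, along with $\Gamma$, all the curves of the surface filled by $\Gamma$ and of its boundary.

The curves of $\Fix_x(h)$ that are disjoint from all its curves form the \emph{canonical multicurve} of $h$ at $x$. A complementary subsurface has either all or none of its curves in $\Fix_x(h)$. In the second case we call it \emph{active}.

For a subsurface $Q$, let $\partial_{\leq2}Q$ be the set of subsets with one or two elements of the Gromov boundary of its curve graph (the Farey graph in complexity $1$). We use the following results; see also \cite[Sections~2.3 and~3.2]{Gu}.

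\begin{Th}[Kida {\cite[Section~5.3, Lemma~5.8, Proposition~5.18]{Ki09}}, {\cite[Lemma~3.20]{Ki10}}]\label{th:kida}\leavevmode
\begin{enumerate}[(1),noitemsep]
\item Let $h\in H$ have infinite order, with constant canonical multicurve on $U$, and let $Q$ be active. There is a measurable $\gen h|_U$-equivariant map $U\to\partial_{\leq2}Q$ that contains, pointwise, every other such map.
\item Suppose that a subgroupoid over $U$ fixes a multicurve, and that on each complementary subsurface $Q$ it either is trivial or has an equivariant measurable map $U\to\partial_{\leq2}Q$. Then it is amenable.
\item If $h,k\in H$ generate a free group of rank two, then $\gen h|_U$ and $\gen k|_U$ generate a nonamenable groupoid.
\end{enumerate}
\end{Th}

For a curve $a$ of $\Sigma$, let $\theta_x(a)$ consist of the curves of the canonical multicurve of $t_a$ and of its active subsurfaces. For a subsurface $Q\in\theta_x(a)$, let $\Lambda_x(a,Q)$ be the value at $x$ of the maximal map in (1). These data are canonical, so for all $h\in H$,
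\begin{equation}\label{eq:equiv}
\theta_{h\cdot x}(ha)=\rho(h,x)\theta_x(a),\qquad
\Lambda_{h\cdot x}(ha,\rho(h,x)Q)=\rho(h,x)\Lambda_x(a,Q).
\end{equation}

\subsection{Twist systems}

\begin{Def}
A \emph{twist system} assigns to each curve $a$ of $\Sigma$ a compatible family $\theta(a)$ of domains of $\Sigma'$, containing the boundary curves of its members, so that the following hold.
\begin{enumerate}[(T1),noitemsep]
\item If $a$ and $b$ are disjoint, then $\theta(a)$ and $\theta(b)$ are compatible.
\item Suppose that $\theta(a)$ and $\theta(c)$ are compatible. Suppose also that for each subsurface $Q\in\theta(a)$ there is a path in $\C(\Sigma)$ from $a$ to a curve disjoint from $c$, all of whose vertices $z$ satisfy $Q\in\theta(z)$. Then $a$ and $c$ are disjoint.
\item Let $h=T_a$ and $A=\theta(a)$, or let $h=T_aT_b^{-1}$ and $A=\theta(a)\cup\theta(b)$ with $a,b$ disjoint. For every curve $c$, there are infinitely many integers $n$ of each sign such that $\theta(h^nc)=\varphi\,\theta(c)$ for some mapping class $\varphi$ supported on $A$.
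\end{enumerate}
We denote by $\sigma(a)$ the multicurve formed by the curves in $\theta(a)$.
\end{Def}

\begin{Prop}\label{prop:system}
Under Setting~\ref{setting}, $\theta_x$ is a twist system for almost every $x$.
\end{Prop}
\begin{proof}
There are countably many curves and domains. So we may check each property on a set $U$ where the finitely many families $\theta_x(\cdot)$ involved are constant.

\smallskip\noindent\emph{(T1).} By \eqref{eq:equiv}, the set $\{(x,\gamma)\mid\gamma\in\sigma_x(b)\}$ is $t_a$-invariant. It has finite measure, so $\sigma_x(b)\subseteq\Fix_x(t_a)$. Hence $\sigma_x(b)$ is disjoint from $\sigma_x(a)$ and has no curve in an active subsurface of $t_a$. The same holds with $a$ and $b$ exchanged, and compatibility follows. If a subsurface $Q$ lies in both families, then $\Lambda(b,Q)$ is $t_a$-equivariant, so it is contained in $\Lambda(a,Q)$. By symmetry,
\begin{equation}\label{eq:label}
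\Lambda_x(a,Q)=\Lambda_x(b,Q).
\end{equation}

\noindent\emph{(T3).} We treat $h=T_aT_b^{-1}$, the other case being simpler. Some power $k$ of $h$ lies in $\gen{t_a,t_b}$. The set $Y=Y(t_a)\cap Y(t_b)$ is invariant under $t_a$ and $t_b$. On $L^2(Y)$, the projections onto the invariant functions of $t_a$ and of $t_b$ are commuting conditional expectations. Applying both to a strictly positive function gives a strictly positive invariant function in $L^2(Y)$. Its superlevel sets show that $Y\subseteq Y(k)$.

Therefore $\Fix_x(k)$ contains $\sigma(a)\cup\sigma(b)$, and every curve of every complementary subsurface that is not in $A$. After a countable partition of $U$, all elements of $\rho(\gen k|_U)$ are thus supported on $A$. By Poincar\'e recurrence, for almost every $x\in U$ there are infinitely many $n$ of each sign with $y=k^{-n}\cdot x\in U$. For these, \eqref{eq:equiv} gives $\theta_x(k^nc)=\rho(k^n,y)\theta_x(c)$.

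\smallskip\noindent\emph{(T2).} Suppose that the hypotheses hold on $U$ and that $a$ meets $c$. Shrink $U$ so that $\rho(\gen{t_c}|_U)$ is supported on $\theta(c)$. Choose $n\neq0$ such that the set $U'$ of $x\in U$ with $y=t_c^{-n}\cdot x\in U$ has positive measure. The curve $d=t_c^na$ meets $a$.

For $x\in U'$, the element $\varphi=\rho(t_c^n,y)$ preserves each domain of $\theta(a)$, so $\theta_x(d)=\theta_x(a)$. Let $Q\in\theta(a)$ be a subsurface, and let $z$ be the last vertex of the corresponding path. Since $t_cz=z$, equations \eqref{eq:equiv} and \eqref{eq:label} give
$$\Lambda_x(d,Q)=\varphi\Lambda_y(a,Q)=\varphi\Lambda_y(z,Q)=\Lambda_x(z,Q)=\Lambda_x(a,Q).$$
After shrinking $U'$, the groupoids $\gen{t_a}|_{U'}$ and $\gen{t_d}|_{U'}$ are both supported on $\theta(a)$, and they leave the same maps $\Lambda$ equivariant. By Theorem~\ref{th:kida}(2), they generate an amenable groupoid. But large powers of $t_a$ and $t_d$ generate a free group of rank two, which contradicts Theorem~\ref{th:kida}(3).
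\end{proof}

\section{Rigidity of twist systems}\label{sec:rig}

Throughout this section, $\theta$ is a twist system from $\Sigma$ to $\Sigma'$, with $\kappa(\Sigma)\geq2$.

\paragraph{Structure of the proof.} Section~\ref{sub:equal} settles case (a). In Section~\ref{sub:images} we define the image of a subsurface. In Section~\ref{sub:count} we show that, in case (b), some subsurface of genus $2$ has only \emph{standard} tori. In Sections~\ref{sub:sandwich} and~\ref{sub:extend} we deduce from this that $\Sigma'$ is homeomorphic to $\Sigma$.

\subsection{Surfaces of equal complexity}\label{sub:equal}

\begin{Prop}\label{prop:equal}
We have $\kappa(\Sigma)\leq\kappa(\Sigma')$. If equality holds, then each $\theta(a)$ is a single curve, and $\theta$ is an isomorphism $\C(\Sigma)\to\C(\Sigma')$.
\end{Prop}
\begin{proof}
Let $P$ be a pants decomposition of $\Sigma$ and let $a\in P$. Choose a curve $c$ that meets $a$ and no other curve of $P$. If every domain of $\theta(a)$ belonged to $\theta(z)$ for some other $z\in P$, then (T1) and (T2) would make $a$ and $c$ disjoint. So $\theta(a)$ has a domain that belongs to no other $\theta(z)$, $z\in P$.

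The family $\bigcup_{a\in P}\theta(a)$ is compatible. Choosing a curve in each of its domains shows that it has at most $\kappa(\Sigma')$ members. This proves the inequality.

In the case of equality, each $\theta(a)$ is a single domain, and distinct curves of $P$ have distinct domains. A subsurface would have empty boundary, so it would be $\Sigma'$ and would cross the other domains. Hence $\theta(a)$ is a curve. Distinct disjoint curves have distinct disjoint images, and intersecting curves have intersecting images by (T2). We conclude by Theorem~\ref{th:shackleton}.
\end{proof}

\subsection{Images of subsurfaces}\label{sub:images}

From now on, $\Sigma$ is closed of genus $g\geq3$. In particular $\kappa(\Sigma')\geq6$.

\begin{Def}
Let $S\subsetneq\Sigma$ be a subsurface and let $a\in\C(S)$. A domain of $\theta(a)$ is \emph{$S$-essential} if it is
\begin{itemize}[noitemsep]
\item a curve that crosses $\theta(b)$ for some $b\in\C(S)$, or
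\item a subsurface that belongs to no $\theta(z)$ with $z$ a curve missing $S$.
\end{itemize}
Let $F(S)$ be the possibly disconnected surface filled by the $S$-essential domains, and let $f(S)=|\chi(F(S))|$.
\end{Def}

\begin{Lemma}\label{lem:images}
Let $a,b\in\C(S)$.
\begin{enumerate}[(1),noitemsep]
\item An inessential domain of $\theta(a)$ is compatible with $\theta(b)$ and misses $F(S)$. The components of $F(S)$ are subsurfaces.
\item If a curve $z$ misses $S$, then $\theta(z)$ misses $F(S)$. The map $F$ preserves inclusion and disjointness.
\item The family $\theta(a)$ has an essential domain. If all its essential domains are curves and $a$ meets $b$, then one of them crosses $\theta(b)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The compatibility in (1) holds by definition for curves and by (T1) for subsurfaces. So an inessential domain is disjoint from all the essential ones, while each essential curve crosses an essential domain. This gives (1).

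By (T1), a domain of $\theta(z)$ is compatible with every essential domain, and by definition it equals none of them. So it misses $F(S)$, and $F$ preserves disjointness. If $S\subseteq S'$, then $S$-essential domains are $S'$-essential. This gives (2).

If all essential domains of $\theta(a)$ are curves and none crosses $\theta(b)$, then (T2) applies, with paths of length one, and $a$ and $b$ are disjoint. This gives (3).
\end{proof}

\begin{Lemma}\label{lem:enter}
Assume that $F(S)$ is connected. Let $s\in\C(S)$ be such that the essential domains of $\theta(s)$ are curves. Let $c$ be a curve disjoint from $s$, and assume that some $a\in\C(S)$ meets both $s$ and $c$. Then $\sigma(c)$ does not miss $F(S)$.
\end{Lemma}
\begin{proof}
Suppose that it does. The family $\theta(c)$ is compatible with an essential curve of $\theta(s)$, so none of its members contains $F(S)$. Hence all of $\theta(c)$ misses $F(S)$.

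By (T3), there is $n\neq0$ such that $d=T_a^ns$ satisfies $\theta(d)=\varphi\,\theta(s)$ with $\varphi$ supported on $\theta(a)$. By Lemma~\ref{lem:images}(1), $\varphi$ preserves $F(S)$ and each inessential domain of $\theta(s)$. So $\theta(d)$ consists of curves of $F(S)$ and of inessential domains of $\theta(s)$, and it is compatible with $\theta(c)$. Each subsurface in $\theta(d)$ lies in $\theta(s)$ and in $\theta(z)$ for some $z$ missing $S$. Using the path $d,z,s$ in (T2), we find that $d$ and $c$ are disjoint. This is false, because $a$ meets both $s$ and $c$, which are disjoint.
\end{proof}

\subsection{Finding standard tori}\label{sub:count}

\begin{Def}
A torus $O\subset\Sigma$ is \emph{standard} if $F(O)$ is a torus and $F(O)\notin\theta(a)$ for all $a\in\C(O)$.
\end{Def}

In that case, by Lemma~\ref{lem:images}(3), each $\theta(a)$ has exactly one $O$-essential domain. It is a curve $\iota_O(a)$ of $F(O)$, and the map $\iota_O$ is injective.

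\begin{Lemma}\label{lem:V}
Let $V\subset\Sigma$ be a two-holed torus. Then $f(V)\geq2$. If $f(V)=2$, then every torus in $V$ is standard.
\end{Lemma}
\begin{proof}
Assume that $f(V)\leq2$. For $a\in\C(V)$, let $X_a$ be the component of complexity $1$ of $V\setminus a$. Then $F(V)$ contains the nonempty surface $F(X_a)$, and also the $V$-essential domains of $\theta(a)$, which miss $F(X_a)$. So $F(V)$ is not a single subsurface of complexity $1$. It is therefore a union of two tori or a two-holed torus, and $f(V)=2$.

Suppose that $F(V)$ is a union of two tori. Then $F(X_a)$ is one of them, and the $V$-essential domains of $\theta(a)$ lie in the other. Each $b\in\C(X_a)$ has an essential domain in $F(X_a)$. So the curve graph of $V$ is bipartite, which is absurd since it contains pentagons.

Thus $F(V)$ is a two-holed torus. Each $\theta(a)$ has a single $V$-essential domain, which is a curve $\lambda(a)$, and $F(X_a)$ is the component of complexity $1$ of $F(V)\setminus\lambda(a)$. By Lemma~\ref{lem:images}(3), $\lambda$ preserves intersection. It remains to show that $\lambda(\partial O)$ separates $F(V)$ for each torus $O\subset V$.

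Suppose that it does not. The torus $O$ is the complement of an arc $e$ joining the two components of $\partial V$. Let $e'$ be another such arc, disjoint from $e$, with complementary torus $O'$. The complement of $V$ is connected or has two components of positive genus. So there are disjoint curves $c$ and $c'$ that meet $V$ in one or two copies of $e$ and of $e'$ respectively.

By Lemmas~\ref{lem:enter} and~\ref{lem:images}(2), $\sigma(c)$ misses $F(O)=F(V)\setminus\lambda(\partial O)$ but does not miss $F(V)$. Hence $\lambda(\partial O)\in\sigma(c)$. Likewise, $\sigma(c')$ either contains $\lambda(\partial O')$ or meets $F(V)$ in an arc of the pair of pants $F(V)\setminus F(O')$. In both cases it crosses $\lambda(\partial O)$, since $\lambda(\partial O)$ crosses $\lambda(\partial O')$. This contradicts (T1).
\end{proof}

\begin{Prop}\label{prop:count}
If $|\chi(\Sigma')|<3g-3$, then $\Sigma$ has a subsurface $R$ of genus $2$ with connected boundary in which every torus is standard.
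\end{Prop}
\begin{proof}
Suppose not. Let $S$ be a subsurface of genus $k\geq1$ with $r\in\{1,2\}$ boundary components. We claim that $S$ contains pairwise disjoint subsurfaces whose values of $f$ add up to at least $3(k-1)+r$.

If $k=1$, take $S$ itself, using Lemma~\ref{lem:V} when $r=2$. If $k\geq2$, then $S$ contains a torus that is not standard. Join this torus to a component of $\partial S$ by an arc. A regular neighbourhood of the torus, the arc and that component is a two-holed torus $V$, and $f(V)\geq3$ by Lemma~\ref{lem:V}. The surface $S\setminus V$ has genus $k-1$ and $r$ boundary components, so the claim follows by induction.

Disjoint subsurfaces have disjoint images, and $|\chi(\Sigma')|\leq3g-4$. Applying the claim to the complement of a torus $O$ gives $f(O)\leq(3g-4)-(3g-5)=1$, so $F(O)$ is a torus. Applying it to the complement of a nonseparating curve $a$ gives images of total size at least $3g-4$, all missed by $\theta(a)$. So $\theta(a)$ contains no subsurface. Hence every torus of $\Sigma$ is standard, a contradiction.
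\end{proof}

\subsection{Monotonicity and recurrence}\label{sub:sandwich}

Fix a complete hyperbolic metric on $\Sigma'$ and realise curves as geodesics. A \emph{line} is a geodesic of the universal cover $\mathbb H^2$.

\begin{Lemma}\label{lem:torus}
Let $O$ be a standard torus.
\begin{enumerate}[(1),noitemsep]
\item If a curve $c$ meets $O$ in one arc, of slope $s$, then $\sigma(c)$ either contains $\iota_O(s)$ or meets $F(O)$ in a nonempty union of arcs of slope $\iota_O(s)$.
\item If moreover $c$ is disjoint from a curve that meets $O$ in one arc of another slope, then the second case holds.
\item The map $\iota_O$ is induced by a homeomorphism $O\to F(O)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
By Lemma~\ref{lem:enter}, $\sigma(c)$ does not miss $F(O)$, and by (T1) it is disjoint from $\iota_O(s)$. This gives (1). A curve of a torus crosses every other curve and every arc of another slope, so (T1) gives (2).

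If $s,s'\in\C(O)$ meet once, then there are disjoint curves meeting $O$ in single arcs of slopes $s$ and $s'$; use \eqref{eq:path} with $a$ in $O$ and $b$ outside $O$. So $F(O)$ has disjoint arcs of slopes $\iota_O(s)$ and $\iota_O(s')$, and these two curves meet once. This gives (3).
\end{proof}

The next lemma is the main tool. Let $O$ be a standard torus, let $a\in\C(O)$, and let $b$ be a curve missing $O$. Let $c$ be a curve that meets $O$ in one arc and meets each of $a$ and $b$ once, and put $c_k=(T_aT_b^{-1})^kc$. In a lift $\widetilde O$ of $F(O)$, choose a lift $\tilde a$ of $\iota_O(a)$, and a boundary line $D$ that no other lift of $\iota_O(a)$ separates from $\tilde a$. Cut $\mathbb H^2$ along the lifts of $\sigma(a)\cup\sigma(b)$, and let $Z$ be the closed convex region that contains $\tilde a$ and $D$. Let $L_k$ be the set of lifts of curves of $\sigma(c_k)$ that cross $\tilde a$ and $D$.

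\begin{Lemma}\label{lem:sandwich}
Each $L_k$ is nonempty. If a line $\mu\subset Z$ is crossed by some line of $L_0$, then it is crossed by every line of every $L_k$.
\end{Lemma}
\begin{proof}
Let $s$ be the slope of $c$ in $O$. By \eqref{eq:path} and Lemma~\ref{lem:torus}, $\sigma(c_k)$ meets $F(O)$ in a nonempty union of arcs of slope $T_{\iota_O(a)}^{\pm k}\iota_O(s)$, with a fixed sign. So $L_k\neq\varnothing$. Moreover, the lines of $L_k$ leave $\widetilde O$ through $D$ and through $\tau^kD_0$, where $D_0$ is a boundary line on the other side of $\tilde a$, and $\tau$ generates the stabiliser of $\tilde a$.

Choose any $\ell_k\in L_k$ for each $k$. By \eqref{eq:path} and (T1), consecutive lines $\ell_k$ are disjoint. The lines $\tau^kD_0$ occur in order along $\tilde a$, so $\ell_{k-1}$ and $\ell_{k+1}$ lie on opposite sides of $\ell_k$. By induction,
\begin{equation}\label{eq:nested}
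\ell_k\text{ separates }\ell_m\text{ from }\ell_n\text{ whenever }m<k<n.
\end{equation}

By (T3), for infinitely many $n$ of each sign we have $\sigma(c_n)=\varphi\,\sigma(c)$ with $\varphi$ supported on $\theta(a)\cup\theta(b)$. The subsurfaces in this family miss $F(O)$, so $\varphi$ is the identity on the component covered by $Z$. Hence $\varphi$ has a lift that fixes the endpoints of every line in $Z$, in particular those of $\tilde a$, $D$ and $\mu$. This lift sends a line of $L_0$ crossing $\mu$, after straightening, to a line of $L_n$ crossing $\mu$.

Given $\ell_k\in L_k$, we can thus choose $m<k<n$ and lines $\ell_m\in L_m$, $\ell_n\in L_n$ that cross $\mu$. By \eqref{eq:nested}, $\ell_k$ crosses $\mu$.
\end{proof}

\subsection{From genus two to the whole surface}\label{sub:extend}

In this subsection, $R\subset\Sigma$ is a subsurface of genus $2$ with connected boundary in which every torus is standard. Its complement $W$ has genus $g-2\geq1$. We make no assumption on the size of $\Sigma'$.

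\begin{Lemma}\label{lem:j}
There is an embedding $j:R\to\Sigma'$ that induces $\iota_O$ on every torus $O\subset R$. For each nonseparating curve $a$ of $R$, the domains of $\theta(a)$ other than $j(a)$ miss $j(R)$.
\end{Lemma}
\begin{proof}
Let $\varepsilon(O)$ be the orientation sign of the homeomorphism inducing $\iota_O$. Let $b$ and $b'$ be disjoint curves of $R$, each meeting $a$ once, and let $O$ and $O'$ be the tori filled by $a,b$ and by $a,b'$. By Lemma~\ref{lem:torus}(1), $\sigma(b')$ crosses $\iota_O(a)$. So this curve is $O'$-essential and equals $\iota_{O'}(a)$. Next, the curves $\iota_O(b)$ and $\iota_{O'}(b')$ are disjoint, and so are $\iota_O(T_ab)$ and $\iota_{O'}(T_ab')$. If $\varepsilon(O)\neq\varepsilon(O')$, the last two would have algebraic intersection number $\pm2$. Thus $\varepsilon(O)=\varepsilon(O')$.

Tori containing $a$ correspond to arcs of $R\setminus a$ joining the two sides of $a$, and disjoint arcs close up to disjoint curves. Any two such arcs are joined by a sequence of successively disjoint ones, by surgery at a first intersection point. Hence $\iota(a)=\iota_O(a)$ and $\varepsilon(O)$ do not depend on the torus $O\supset a$. Any two nonseparating curves of $R$ are joined by a sequence with consecutive intersection numbers one, so $\varepsilon$ is constant. Lemma~\ref{lem:genus2} now gives $j$.

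A domain of $\theta(a)$ other than $j(a)$ misses $F(O)=j(O)$ for every torus $O\subset R$ containing $a$, and these tori fill $R$.
\end{proof}

The curve $j(\partial R)$ is essential, since $\kappa(\Sigma')\geq6$. A \emph{band curve} is a curve $u\cup e$, where $u\subset R$ and $e\subset W$ are nonseparating arcs with the same endpoints.

\begin{Lemma}\label{lem:band}
Let $e$ be a nonseparating arc of $W$ with endpoints $x_+$ and $x_-$. There is an arc $\alpha(e)$ outside $j(R)$, with endpoints $j(x_\pm)$, with the following property. For every band curve $c=u\cup e$, the curve $j(u)\cup\alpha(e)$ is the only curve of $\sigma(c)$ that does not miss $j(R)$.
\end{Lemma}
\begin{proof}
\textbf{Step 1.} \emph{The multicurve $\sigma(c)$ meets $j(R)$ in a nonempty union of arcs parallel to $j(u)$.}

Some torus of $R$ meets $u$ in one arc, so $\sigma(c)$ does not miss $j(R)$, by Lemma~\ref{lem:torus}(1). It is disjoint from $j(d)$ for every nonseparating curve $d$ of $R$ disjoint from $u$, and these curves fill $R\setminus u$. So its trace on $j(R)$ consists of arcs parallel to $j(u)$ and of boundary curves of $j(R\setminus u)$.

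There is a band curve $c'=u'\cup e'$, disjoint from $c$, whose endpoints alternate with $x_\pm$ on $\partial R$, and the same description applies to it. Both boundary curves of $R\setminus u$ cross $u'$ and cross both boundary curves of $R\setminus u'$. By (T1), their images are not in $\sigma(c)$. This completes Step~1.

Each nonseparating curve $a$ of $R$ is disjoint from some band curve. So Step~1 also shows that $j(\partial R)\notin\sigma(a)$.

\smallskip\noindent\textbf{Step 2.} \emph{Following $\sigma(c)$ out of $j(R)$.}

Let $O_1,O_2\subset R$ be disjoint tori, each meeting $u$ in one arc, with $O_1$ met first from $x_+$. Choose $a_1,a_2\in\C(O_1)$ that meet $u$ once and each other once, and choose $b_1,b_2\in\C(O_2)$ likewise. Consider the curves of $\sigma(a_1)$, $\sigma(a_2)$, $\sigma(b_1)$ and $\sigma(b_2)$ that miss $j(R)$. By Lemma~\ref{lem:images}(1) and (T1), they form, together with $j(\partial R)$, a multicurve $m$.

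Let $\tilde u$ be a lift of $j(u)$, and let $E$ be the lift of $j(\partial R)$ containing its $x_+$-end. Let $\ell$ be a lift of a curve of $\sigma(c)$ that runs parallel to $\tilde u$. Let $E'$ be the first lift of a curve of $m$ that $\ell$ meets after leaving through $E$.

Apply Lemma~\ref{lem:sandwich} with $O=O_1$, $a\in\{a_1,a_2\}$ and $b\in\{b_1,b_2\}$. For $\tilde a$ and $D$, take the lifts of $j(a)$ and $j(\partial O_1)$ that $\tilde u$ crosses in this order on its way to $E$. Strictly between $\tilde a$ and $E'$, the line $\ell$ meets no lift of $\sigma(a)\cup\sigma(b)$. So $E'\subset Z$, and every line of every $L_k$ crosses $E'$.

Suppose that $E'$ lifts a curve of $\sigma(a_1)$, and take $(a,b)=(a_2,b_1)$. One of $c_{1},c_{-1}$ has slope $a_1$ in $O_1$, so it is disjoint from $a_1$. Yet its multicurve crosses $\sigma(a_1)$, contradicting (T1). The same argument applies to $a_2$, and to $b_1$ and $b_2$; for $b_1$, take $(a,b)=(a_1,b_2)$. Therefore $E'$ is a lift of $j(\partial R)$.

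Taking $k=0$ shows that $E'$ does not depend on $\ell$, so we denote it by $E'_+(\tilde u)$. Taking $k=\pm1$ shows that it is unchanged when $u$ undergoes a move and the $x_+$-end of $\tilde u$ is kept fixed. Exchanging the roles of $O_1$ and $O_2$, we obtain a line $E'_-(\tilde u)$ with the same properties at the other end.

\smallskip\noindent\textbf{Step 3.} \emph{Conclusion.}

After crossing $E'$, the line $\ell$ runs parallel to another lift $\tilde v$ of $j(u)$, with one end on $E'$. If this were its $x_+$-end, then $E'_+(\tilde v)=E$. The deck transformation sending $\tilde u$ to $\tilde v$ would then exchange $E$ and $E'$, and would have a fixed point. So it is the $x_-$-end, and $E'_-(\tilde v)=E$.

The stabiliser of $E'$ permutes simply transitively the lifts of $j(u)$ whose $x_-$-end is on $E'$, and none of its nontrivial elements preserves $E$. So $\tilde v$ is determined by $\tilde u$. Iterating in both directions, $\ell$ is the axis of the deck transformation sending $\tilde u$ to $\tilde v$.

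Thus exactly one curve of $\sigma(c)$ meets $j(R)$, and it has the form $j(u)\cup\alpha$. Relative to its endpoints, $\alpha$ is determined by the lines $E'_\pm$, so it is unchanged by moves. By Lemma~\ref{lem:moves}, it does not depend on $u$.
\end{proof}

\begin{Prop}\label{prop:extend}
The surface $\Sigma'$ is homeomorphic to $\Sigma$.
\end{Prop}
\begin{proof}
\textbf{Step 1.} \emph{Embedding $\Sigma$ with some discs removed.}

Choose disjoint nonseparating arcs $e_i$ that cut $W$ into hexagons, with sides alternately in the arcs and in $\partial R$. For instance, collapse $\partial W$ to a point, write the result as a polygon with opposite sides identified, and add the diagonals from one vertex.

Given two of these arcs, $e$ and $e'$, choose disjoint band curves $u\cup e$ and $u'\cup e'$ with $u$ and $u'$ not parallel. By (T1), the curves $j(u)\cup\alpha(e)$ and $j(u')\cup\alpha(e')$ have intersection number zero. A bigon between them cannot enter $j(R)$, since it would make $u$ and $u'$ parallel. So $\alpha(e)$ and $\alpha(e')$ are disjoint once they are in minimal position relative to their endpoints.

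Let $\Sigma^\circ$ be the union of $R$ and of thin bands around the $e_i$. It is $\Sigma$ minus one disc in each hexagon. We have shown that $j$ extends to an embedding $J:\Sigma^\circ\to\Sigma'$ with $J(e_i)=\alpha(e_i)$. It suffices to prove that $J(\delta)$ is null-homotopic for each component $\delta$ of $\partial\Sigma^\circ$. Indeed, $\Sigma'$ is then obtained from $J(\Sigma^\circ)$ by adding discs.

\smallskip\noindent\textbf{Step 2.} \emph{Three band curves.}

Let $e_1,e_2,e_3$ be the arcs of the hexagon containing $\delta$. Let $x\in e_1$ and $y\in e_2$ be the ends of the side of the hexagon between $e_1$ and $e_2$. Let $x'$ and $y'$ be the other endpoints of $e_1$ and $e_2$.

Fix a torus $O\subset R$. Choose a nonseparating arc of $R\setminus O$ from $y'$ to $x$. In its complement, choose an arc from $x'$ to $y$ that meets $O$ in one essential arc. Now exchange the ends of these two arcs near the side $xy$. We get an arc $u$ from $x'$ to $x$ and an arc $v$ from $y'$ to $y$, which cross exactly once, next to $xy$. The arc $u$ meets $O$ in one arc, and $v$ misses $O$. Put $c=u\cup e_1$ and $b=v\cup e_2$, and let $a\in\C(O)$ meet $u$ once.

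One of the two curves $c_{\pm1}=(T_aT_b^{-1})^{\pm1}c$ runs along $e_1$ to $x$, then turns and runs along $e_2$ on the side of the hexagon. Pushing this portion across the hexagon shows that it is isotopic in $\Sigma$ to a band curve $c^*=u^*\cup e_3$. We draw $c^*$ in $\Sigma^\circ$ so that it meets $b$ only once, in $R$ next to $y'$.

Let $q$ be the point where $u$ leaves $O$ towards $x'$; it also lies on $c^*$. Let $\gamma$ be the path from $q$ to $b$ along $c$ through $e_1$. Let $\gamma^*$ be the path from $q$ to $b$ along $c^*$ through $e_3$. Joining their endpoints along $b$ through $e_2$ gives a loop that is freely homotopic to $\delta$ in $\Sigma^\circ$.

\smallskip\noindent\textbf{Step 3.} \emph{The curve $J(\delta)$ is trivial.}

By Lemma~\ref{lem:band}, $J(c)\in\sigma(c)$, $J(c^*)\in\sigma(c^*)$ and $J(b)\in\sigma(b)$. Let $\beta$ be a curve of $\sigma(a)\cup\sigma(b)$ other than $j(a)$ and $J(b)$. It misses $j(R)$, by Lemmas~\ref{lem:j} and~\ref{lem:band}. Each of $a$ and $b$ is disjoint from some band curve through $e_1$, and from some band curve through $e_3$. By (T1), $\beta$ can therefore be made disjoint from $\alpha(e_1)$ and $\alpha(e_3)$ as well. So each of $J(c)$ and $J(c^*)$ meets $\sigma(a)\cup\sigma(b)$ exactly twice: once on $j(a)$ and once on $J(b)$.

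Consider the lifts of $J(c)$ and $J(c^*)$ through a common lift of $J(q)$. They cross the same lift $D$ of $j(\partial O)$ and the same lift $\tilde a$ of $j(a)$. In the notation of Lemma~\ref{lem:sandwich}, they define lines $\ell\in L_0$ and $\ell^*\in L_{\pm1}$. Both enter $Z$ through $\tilde a$, and they leave it through lifts $\tilde b$ and $\tilde b^*$ of $J(b)$. By Lemma~\ref{lem:sandwich}, $\ell^*$ crosses $\tilde b$. Since $Z$ is convex, $\tilde b^*=\tilde b$.

Thus the lifts of $J(\gamma)$ and $J(\gamma^*)$ from a common point end on the same lift of $J(b)$. By Step~2, $J(\delta)$ is conjugate to a power of $J(b)$ in $\pi_1(\Sigma')$. Some curve of $j(R)$ meets $J(b)$ once, and it is disjoint from $J(\delta)$. By algebraic intersection numbers, this power is zero.
\end{proof}

\section{Conclusion}\label{sec:concl}

We first prove a more precise form of Theorem~\ref{main}. Let $I$ be the countable set of isomorphisms $\C(\Sigma)\to\C(\Sigma')$, on which $G\times H$ acts by composition on both sides.

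\begin{Th}\label{th:taut}
Under Setting~\ref{setting}, assume condition (a) or (b) of Theorem~\ref{main}. Then $\kappa(\Sigma)=\kappa(\Sigma')$, and there is a measurable $(G\times H)$-equivariant map $\Phi:\Omega\to I$. In particular, the surfaces are homeomorphic or form one of the two exceptional pairs.
\end{Th}
\begin{proof}
By Proposition~\ref{prop:system}, almost every $\theta_x$ is a twist system. Assume (b). If $\Sigma$ has genus $2$, then $|\chi(\Sigma')|\leq2$, so $\kappa(\Sigma')\leq3$ and (a) holds. If $\Sigma$ has genus at least $3$, then $\Sigma'$ is homeomorphic to $\Sigma$ by Propositions~\ref{prop:count} and~\ref{prop:extend}, and (a) holds again.

By Proposition~\ref{prop:equal}, the complexities are equal and $\theta_x\in I$ for almost every $x$. Define $\Phi(\varphi x)=\varphi\circ\theta_x$ for $\varphi\in G$ and $x\in X$. This map is equivariant by \eqref{eq:equiv}. The last assertion follows from Theorem~\ref{th:shackleton}.
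\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A coupling from $\Mod(\Sigma)$ to $\Mod(\Sigma')$ is also a coupling from $H=\Mod(\Sigma)$ to the finite-index subgroup $G$, so Theorem~\ref{th:taut} applies. Since $G$ is torsion-free, it acts freely on $I$ by Theorem~\ref{th:shackleton}. The $G$-translates of a fibre of $\Phi$ are therefore pairwise disjoint, and each fibre has measure at most that of $X$.

The group $H$ has finitely many orbits in $I$. So a finite union of fibres meets almost every $H$-orbit in $\Omega$, and the fundamental domain of $H$ has finite measure. Conversely, the mapping class groups of an exceptional pair are commensurable by Theorem~\ref{th:shackleton}, so a coupling exists.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:genus}]
By Theorem~\ref{main}, if the target surface is not $\Sigma_g$, then $2h-2\geq3g-3$, respectively $2g-2+p\geq3g-3$. For an injection of a finite-index subgroup $H$, apply Theorem~\ref{th:taut} to the target group, with its commuting actions by left and right translation.
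\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:birman}]
Let $\rho$ be such a cocycle, and let $\pi:\Mod(\Sigma_{g,1})\to\Mod(\Sigma_g)$ be the forgetful map. On $\Omega=X\times\Mod(\Sigma_{g,1})$, let $H$ act by $h(x,\varphi)=(hx,\rho(h,x)\varphi)$, and let $\Mod(\Sigma_{g,1})$ act by right translation. The map $(x,\varphi)\mapsto\pi(\varphi)$ is $H$-equivariant, so the action of $H$ is free and has a Borel fundamental domain. Thus $\Omega$ is a measurable embedding coupling. Since $|\chi(\Sigma_{g,1})|=2g-1<3g-3$, this contradicts Theorem~\ref{th:taut}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nielsen}]
Suppose that $H$ lifts to a group of homeomorphisms preserving a Borel probability measure on $X=\Sigma_g$. Fix a base point. Choose, in a Borel way, homeomorphisms $\psi_x$ isotopic to the identity that send the base point to $x$. The class of $\psi_{hx}^{-1}\circ h\circ\psi_x$ in $\Mod(\Sigma_{g,1})$ defines a cocycle that projects to $h$. This contradicts Corollary~\ref{cor:birman}.
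\end{proof}

\end{document}
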